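# The fundamental groups of separable II₁ factors are exactly the Polishable subgroups of ℝ₊*

Claude

*Autonomous unpublished manuscript*

**Abstract.** Murray and von Neumann asked which subgroups of $\mathbb R_+^*$ are fundamental groups of II₁ factors. We show that, for factors with separable predual, they are exactly the Polishable subgroups. Each of them is realized by a free ergodic action of $\mathbb F_\infty$, which proves a conjecture of Popa and Vaes. Each is also realized by the von Neumann algebra of a countable icc group.

## 1. Introduction

All von Neumann algebras have separable predual. The fundamental group of a II₁ factor $M$ is $\mathcal F(M)=\{t>0: M^t\cong M\}$. Equivalently, it is the group of constants by which automorphisms of $M\bar\otimes B(\ell^2)$ scale the trace. The fundamental group of a II₁ equivalence relation is defined in the same way. Murray and von Neumann [MvN] asked which groups occur.

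### Previous results

Connes [C] showed that $\mathcal F(L(\Gamma))$ is countable when $\Gamma$ is icc with property (T). Popa realized the trivial group [P1] and then every countable subgroup of $\mathbb R_+^*$ [P2]. Other constructions for countable subgroups were given by Ioana, Peterson and Popa [IPP] and by Houdayer [H].

The strongest realization theorem is due to Popa and Vaes [PV1, PV2]. They realized a family of $\sigma$-compact groups, including groups of every Hausdorff dimension in $(0,1)$, by free ergodic actions of $\mathbb F_\infty$. Deprez [D] gave explicit constructions and showed that every fundamental group of a II₁ relation is that of a factor.

A subgroup of $\mathbb R_+^*$ is *Polishable* if it has a Polish group topology for which the inclusion into $\mathbb R_+^*$ is continuous. Fundamental groups are Polishable [PV1, Proposition 2.1], and this was the only known restriction. Popa and Vaes did not expect it to be sufficient [PV1, Remark 2.2]. They conjectured that every fundamental group is realized by a free ergodic action of $\mathbb F_\infty$.

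Less was known for group factors. The values $\{1\}$ and $\mathbb R_+^*$ occur, and property (T) factors with nontrivial fundamental group were found very recently [E]. To our knowledge, no group factor was known with fundamental group $\pi^{\mathbb Z}$, or with an uncountable proper subgroup of $\mathbb R_+^*$ as fundamental group.

### New results

**Theorem A.** *For a subgroup $F\subset\mathbb R_+^*$, the following are equivalent.*

1. *$F$ is Polishable.*
2. *$F$ is the fundamental group of a II₁ factor with separable predual.*
3. *$F$ is the fundamental group of an ergodic II₁ equivalence relation.*
4. *There is a free ergodic probability measure preserving action of $\mathbb F_\infty$ whose orbit relation and crossed product both have fundamental group $F$.*
5. *$F=\mathcal F(L(\Gamma))$ for a countable icc group $\Gamma$.*

Hjorth [Hj] showed that every uncountable abelian Polish group has Polishable subgroups of arbitrarily high Borel rank. Fundamental groups therefore have unbounded Borel complexity, even for group factors. In particular, they need not be $\sigma$-compact.

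Theorem A follows from two results. Call an action $\Lambda\curvearrowright(Y,\nu)$ of a countable amenable group *admissible* if it is free, ergodic and measure preserving, and $(Y,\nu)$ is a standard, nonatomic, infinite, $\sigma$-finite measure space. Let $\operatorname{Centr}(\Lambda)$ be the group of nonsingular automorphisms of $Y$ commuting with $\Lambda$. By ergodicity, each $\Delta\in\operatorname{Centr}(\Lambda)$ satisfies $\nu(\Delta U)=\operatorname{mod}(\Delta)\nu(U)$ for a constant $\operatorname{mod}(\Delta)>0$.

**Theorem B.** *Every Polishable subgroup of $\mathbb R_+^*$ equals $\operatorname{mod}(\operatorname{Centr}(\Lambda))$ for an admissible action of a countable abelian group $\Lambda$.*

**Theorem C.** *For every admissible action of $\Lambda$, there is a countable icc group $\Gamma$ with $\mathcal F(L(\Gamma))=\operatorname{mod}(\operatorname{Centr}(\Lambda))$.*

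*Proof of Theorem A.* Both (2) and (3) imply (1), by [PV1, Proposition 2.1]. Clearly (4) implies (2) and (3), and (5) implies (2). Popa and Vaes proved that $\operatorname{mod}(\operatorname{Centr}(\Lambda))$ satisfies (4) for every admissible action ([PV1, Theorem 5.3 and (2.2)]; see also [PV2, Theorem 3.1] and its proof). So Theorem B gives (1)⇒(4). Theorems B and C give (1)⇒(5). ∎

To prove Theorem B we write a Polishable group as a quotient of a weighted $\ell^1$ group of integer sequences. This step is in the spirit of Gao and Pestov [GP]. We then realize the sequence group as a centralizer, with the quotient map as its module. The measures used are relatives of the ergodic measures of Aaronson and Nadkarni, described in [PV1, §2].

To prove Theorem C we encode the action in a coloured graph built from automorphisms and subgroups of a compact abelian group. This algebraic form produces a group factor. We recover the graph from the factor by locating rigid subalgebras in an amalgamated free product, following the strategy of [IPP] and [H].

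Statements about measure spaces are understood modulo null sets.

## 2. Proof of Theorem B

Let $F$ be Polishable and put $H=\log F\subset\mathbb R$. As an abelian Polish group, $H$ has a complete compatible invariant metric $d$. Put $\|h\|=d(h,0)+|h|$. This also defines a complete compatible invariant metric.

Fix a countable dense subgroup $H_0\subset H$. Consider the pairs $(h,L)$, with $h\in H_0$ and $L\ge2$ an integer, such that
$$L=2\qquad\text{or}\qquad \|h\|\le 1/L .$$
Let $(h_n,L_n)_{n\ge1}$ list these pairs, each one infinitely often. Call two distinct indices *twins* if they carry the same pair. Define
$$G=\Big\{k\in\mathbb Z^{\mathbb N}:\ \sum_n |k_n|/L_n<\infty\Big\},\qquad \delta(k)=\sum_n k_nh_n .$$

**Step 1: $\delta(G)=H$.** If $k\in G$, only finitely many $n$ have $L_n=2$ and $k_n\ne0$. Hence $\sum_n\|k_nh_n\|<\infty$. The series therefore converges in $H$, and converges absolutely in $\mathbb R$ to the same limit.

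Conversely, let $h\in H$ and choose $g_j\in H_0$ with $\|h-g_j\|\le2^{-j-2}$. The pairs $(g_1,2)$ and $(g_j-g_{j-1},2^j)$, $j\ge2$, occur in our list. Choose one index for each, and let $k$ be the indicator function of these indices. Then $k\in G$ and $\delta(k)=h$.

**Step 2: the measure.** Put $I_n=\{0,\dots,L_n-1\}$. Let $\nu_n$ be the measure on $\mathbb Z$ with $\nu_n(\{a\})$ proportional to $e^{ah_n}$ and $\nu_n(I_n)=1$. Let
$$Y=\{y\in\mathbb Z^{\mathbb N}: y_n\in I_n\text{ for all large }n\}.$$
Let $\nu$ be the measure on $Y$ that restricts to the product measure on each $\mathbb Z^m\times\prod_{n>m}I_n$. It is $\sigma$-finite and infinite. It is nonatomic because every factor is repeated infinitely often. We regard $\nu$ as a measure on $\mathbb Z^{\mathbb N}$.

For $k\in\mathbb Z^{\mathbb N}$ put
$$J_n=I_n\cap(I_n-k_n),\qquad \varepsilon_n(k)=\nu_n(I_n\setminus J_n)+\nu_n\big(I_n\setminus(J_n+k_n)\big).$$
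If $L_n\ge3$, then $L_n|h_n|\le1$, so each point of $I_n$ has mass between $1/(eL_n)$ and $e/L_n$. Each of the two sets in the definition of $\varepsilon_n(k)$ has $\min(L_n,|k_n|)$ points. If $L_n=2$ and $k_n\ne0$, the two sets cover $I_n$, so $1\le\varepsilon_n(k)\le2$. In all cases
$$e^{-1}\min(1,|k_n|/L_n)\le\varepsilon_n(k)\le 2e\min(1,|k_n|/L_n).$$
Consequently
$$k\in G\iff\sum_n\varepsilon_n(k)<\infty. \tag{2.1}$$

**Step 3: translation by $k$ is a nonsingular automorphism exactly when $k\in G$, and it then scales $\nu$ by $e^{\delta(k)}$.**

Suppose translation by $k$ is a nonsingular automorphism. For almost every $y$ in the probability space $Y_0=\prod_nI_n$, both $y+k$ and $y-k$ lie in $Y$. The second Borel–Cantelli lemma gives $\sum_n\varepsilon_n(k)<\infty$, so $k\in G$.

Conversely, let $k\in G$ and put $U_m=\mathbb Z^m\times\prod_{n>m}J_n$. By (2.1) and the first Borel–Cantelli lemma, $\bigcup_mU_m$ and $\bigcup_m(U_m+k)$ are both conull. Translation by $k_n$ scales $\nu_n$ by $e^{k_nh_n}$. Thus, for $C=\{a_1\}\times\dots\times\{a_m\}\times\prod_{n>m}J_n$,
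$$\nu(C+k)=\Big(\prod_n e^{k_nh_n}\Big)\nu(C)=e^{\delta(k)}\nu(C).$$
These sets determine both measures on $\bigcup_mU_m$, which proves the claim.

**Step 4: the action.** Let $\Lambda$ be the group of finitely supported $k$ with $\delta(k)=0$. It acts on $Y$ by translations, freely and preserving $\nu$. It contains $\mathbf e_n-\mathbf e_m$ whenever $n,m$ are twins, where $(\mathbf e_n)$ is the standard basis. We show that the action is ergodic.

For almost every $y\in Y$, every index $n$ has infinitely many twins $m$ with $y_m=0$ and infinitely many with $y_m=1$. Adding a suitable $\pm(\mathbf e_n-\mathbf e_m)$ moves $y_n$ by one unit in either chosen direction and keeps $y_m$ in $I_m$. Finitely many such moves bring $y$ into $Y_0$. So $Y_0+\Lambda$ is conull.

Let $A$ be a $\Lambda$-invariant Borel set. Exchanging twin coordinates adds a multiple of $\mathbf e_n-\mathbf e_m$ to a point. So $A\cap Y_0$ is invariant under the group generated by these exchanges. This group preserves the product probability measure and can move any finite set of coordinates off itself. Approximating by cylinder sets, as in the Hewitt–Savage law, gives $\nu(A\cap Y_0)=\nu(A\cap Y_0)^2$. Hence $A$ is null or conull.

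**Step 5: the centralizer.** If $\Delta\in\operatorname{Centr}(\Lambda)$, the map $y\mapsto\Delta(y)-y\in\mathbb Z^{\mathbb N}$ is $\Lambda$-invariant, hence constant. By Step 3, $\operatorname{Centr}(\Lambda)=G$, with $\operatorname{mod}(k)=e^{\delta(k)}$. By Step 1, the image of $\operatorname{mod}$ is $F$. ∎

This already proves that (1)–(4) in Theorem A are equivalent.

## 3. Construction of the group factor

Fix any admissible action $\Lambda\curvearrowright(Y,\nu)$. The notation of Section 2 is no longer in force.

### 3.1 A rigid group

**Lemma 3.1.** *There is an icc property (T) group $K$ such that, with $Q=L(K)$:*

* *every automorphism of $Q\bar\otimes B(\ell^2)$ is inner;*
* *$K$ has subgroups $C_1,\dots,C_4\cong\mathbb F_\infty$ with $C_k\cap gC_lg^{-1}=\{1\}$ for all $g\in K$ and $k\ne l$.*

*Proof.* Chifan, Ioana, Osin and Sun [CIOS, Corollary 2.10 and Theorem 2.11] construct an icc property (T) group $K$ with $\operatorname{Out}(L(K))=\{1\}$ and $\mathcal F(L(K))=\{1\}$. This gives the first assertion. Their group has a quotient $B$ which is a non-parabolic icc subgroup of a relatively hyperbolic group.

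Such a $B$ is acylindrically hyperbolic [O] and has no nontrivial finite normal subgroup. It therefore contains a hyperbolically embedded copy of $\mathbb F_8$, which is malnormal [DGO, Theorem 2.24 and Proposition 4.33]. Write $\mathbb F_8$ as a free product of four copies of $\mathbb F_2$, and choose a copy of $\mathbb F_\infty$ in each. These four subgroups satisfy the intersection condition in $B$. Being free, they lift isomorphically to $K$, and the lifts satisfy the condition in $K$. ∎

Let $V_1,\dots,V_4$ be copies of $\bigoplus_{\mathbb N}\mathbb Z/2$. Define
$$W_0=K,\qquad W_l=W_{l-1}*_{C_l}(C_l\times V_l),\qquad W=W_4.$$
Thus $W$ is the fundamental group of a star of groups with centre $K$ and four leaves $C_l\times V_l$. Let $o$ be the vertex of the Bass–Serre tree with stabilizer $K$. Edges have four types. The edges of type $l$ at $o$ are indexed by $K/C_l$.

**Lemma 3.2.** *If $c\in C_l\setminus\{1\}$, $w\in W$ and $w^{-1}cw\in K$, then $w\in\langle K,V_l\rangle$.*

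*Proof.* We use induction on the distance from $o$ to $wo$. If $w\notin K$, the first two edges of the geodesic $[o,wo]$ lead to a vertex $gvo$, with $g\in K$ and $v\in V_k$ for some $k$. Since $c$ fixes this geodesic, $c'=g^{-1}cg$ lies in $C_k$. Hence $k=l$. As $v$ commutes with $c'$, the induction hypothesis applies to $c'$ and $(gv)^{-1}w$. ∎

The conjugation representation of $C_l$ on $\ell^2(W)$ has only countably many eigencharacters, whereas $C_l$ has uncountably many homomorphisms to $\{\pm1\}$. For $l=3,4$, fix
$$\chi_l:C_l\to\{\pm1\}\quad\text{that is not an eigencharacter of this representation.}\tag{3.1}$$
Let $\chi_1,\chi_2$ be the trivial characters of $C_1,C_2$.

### 3.2 A dyadic model for the action

Let $X=(\mathbb Z/2)^{\mathbb N}$ with Haar probability measure. For a finite binary word $\alpha$, let $[\alpha]$ be its cylinder set. The next lemma is a version of the tower construction in Dye's theorem.

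**Lemma 3.3.** *There is a measure preserving identification $Y=X\times\mathbb N$ with the following properties.*

(i) *The points $(x,j)$ and $(x',k)$ are in the same orbit if and only if $x$ and $x'$ differ in finitely many coordinates.*

(ii) *Every $\lambda\in\Lambda$ is a countable disjoint union of maps*
$$[\alpha]\times\{j\}\to[\beta]\times\{k\},\qquad(\alpha z,j)\mapsto(\beta z,k),\tag{3.2}$$
*where $\alpha,\beta$ are nonzero words of equal length.*

*Proof.* By ergodicity we can write $Y=Y_0\times\mathbb N$ so that the orbit relation is the product of an ergodic probability measure preserving relation $S$ with the full relation on $\mathbb N$. By [CFW], $S$ is hyperfinite. Each $\lambda$ splits into maps $(y,j)\mapsto(\varphi(y),k)$, where $\varphi$ is a partial isomorphism of $S$. Let $(\varphi_n)$ list all these $\varphi$, together with the identity maps of countably many Borel sets that separate the points of $Y_0$.

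A *tower* is a finite family of disjoint sets, its levels, with a consistent system of partial isomorphisms of $S$ between the levels. It is *dyadic* if its levels partition $Y_0$ and are indexed by the binary words of some length. We refine a dyadic tower by choosing a dyadic tower inside one level, transporting it to the other levels, and appending the new digits. A tower *resolves* $\varphi$ on a level if $\varphi$ is nowhere defined there or agrees there with one of the tower maps. This property persists under refinement.

We claim that, given finitely many $\varphi$ and $\varepsilon>0$, every dyadic tower has a refinement that resolves all of them on levels of total measure greater than $1-\varepsilon$. Cut each $\varphi$ into its pieces between pairs of levels and transport these pieces to one level. This reduces the claim to the case of the trivial tower.

In that case, choose a finite subrelation $S_0\subset S$ such that, outside a set of small measure, each $\varphi$ maps the points of its domain into their own $S_0$-classes. Partition $Y_0$ into countably many towers whose columns are the $S_0$-classes. We can arrange that on each level, each $\varphi$ is either resolved or moves every point out of its $S_0$-class.

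Keep finitely many of these towers. For large $d$, cut them into towers with levels of measure $2^{-d}$, discarding small remainders. The total discarded measure is a multiple of $2^{-d}$, so the discarded set can also be cut into sets of measure $2^{-d}$. By ergodicity, all these towers and sets can be joined into one tower with $2^d$ levels. This proves the claim.

Iterating gives a refining sequence of dyadic towers that eventually resolves each $\varphi_n$ at almost every point. The names of the levels define a measure preserving map $Y_0\to X$. It is an isomorphism, because each of the separating sets is a union of levels. The tower maps become the prefix replacements $\alpha z\mapsto\beta z$, and each $\varphi_n$ is a countable union of these. This gives (i) and (ii), except that a word may be zero. Subdividing by appending $1,01,001,\dots$ makes all words nonzero. ∎

### 3.3 A coloured graph

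Let $\Sigma=\bigcup_d GL_d(\mathbb Z/2)$, where $GL_d$ acts on the first $d$ coordinates of $X$. A *sheet* is a copy $X\times\{i\}$ of $X$ together with indices $j_i,k_i\in\mathbb N$, an element $\sigma_i\in\Sigma$, and closed subgroups $Z_{4,i}\subset Z_{3,i}\subset X$.

Fix an injection $n:\Lambda\to\mathbb N$. We take the following countable family of sheets.

* For every $(j,k,\sigma)\in\mathbb N\times\mathbb N\times\Sigma$, take infinitely many sheets with these data and $Z_{3,i}=Z_{4,i}=X$. Take also infinitely many with these data and $Z_{3,i}=Z_{4,i}=\{0\}$.
* For every $\lambda$ and every piece (3.2) of $\lambda$, with words of length $d$, choose $\sigma\in GL_d(\mathbb Z/2)$ with $\sigma\alpha=\beta$. Take $n(\lambda)$ sheets with data $(j,k,\sigma)$ and
$$Z_{4,i}=[0^d],\qquad Z_{3,i}=[0^d]\cup[\alpha].$$

Let $E$ be the disjoint union of the sheets, each with Haar probability measure. We call its points *edges*, and define their source and range in $Y$ by
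$$s(x,i)=(x,j_i),\qquad r(x,i)=(\sigma_ix,k_i).$$
Put $Z_l=\bigsqcup_iZ_{l,i}\times\{i\}$ for $l=3,4$. An edge is *white* if it lies in $Z_4$, *marked* if it lies in $Z_3\setminus Z_4$, and *black* otherwise.

Two sequences of infinite support that differ in finitely many coordinates lie in the same $\Sigma$-orbit. Lemma 3.3 and the freeness of the action therefore give:

> **(∗)** For almost every $y$, every edge with source $y$ has range in $\Lambda y$. For each $\lambda$, the edges from $y$ to $\lambda y$ consist of infinitely many white edges, infinitely many black edges, and exactly $n(\lambda)$ marked edges.

The measure on $E$ is the integral over $Y$ of the counting measures on the fibres of $s$. By (∗), enumerating the edges of each kind identifies $E$ with $Y\times J$ for a countable set $J$, in such a way that
$$s(y,\iota)=y,\qquad r(y,\iota)=\lambda_\iota y,\qquad\text{the colour of }(y,\iota)\text{ depends only on }\iota.\tag{3.3}$$
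The description by sheets will give a group factor. The description (3.3) will give its symmetries.

Let $V_1$ act on the set of sheet indices, simply transitively on each fibre of $i\mapsto j_i$. Let $V_2$ do the same for $i\mapsto k_i$. Define actions on $E$ by
$$v(x,i)=(x,vi)\quad(v\in V_1),\qquad v(x,i)=(\sigma_{vi}^{-1}\sigma_ix,\,vi)\quad(v\in V_2).$$
Both actions are free. Their orbits are the fibres of $s$ and of $r$, respectively.

Letting $K,V_3,V_4$ act trivially, we obtain a measure preserving action of $W$ on $E$ that maps sheets onto sheets by group isomorphisms. This action is ergodic. Indeed, an invariant function has the form $f\circ s=f'\circ r$. Then $f(y)=f'(\lambda y)$ for all $\lambda$, so $f$ is constant.

### 3.4 The algebra

Put $D=L^\infty(E)$. Let $\mathcal A\subset\mathcal U(D)$ be the group of functions whose restriction to each sheet is a continuous character of $X$. This group is $W$-invariant.

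For $l=3,4$ and each $i$, choose a homomorphism of $V_l$ onto the annihilator of $Z_{l,i}$ in $\widehat X$. Together these define a homomorphism $V_l\to\mathcal A$, $v\mapsto a_v$, with
$$Z_l=\{e\in E: a_v(e)=1\text{ for all }v\in V_l\}.\tag{3.4}$$

Let $P=Q\bar\otimes D$ and $B_l=L(C_l)\bar\otimes D\subset P$. Write $u_g$, $g\in K$, for the canonical unitaries of $Q$. Define $N_l=B_l\rtimes V_l$ using the following actions.

* For $l=1,2$, the group $V_l$ acts on $D$ as above and trivially on $L(C_l)$.
* For $l=3,4$, it acts trivially on $D$. An element $v$ fixes $u_c$ if $\chi_l(c)=1$, and sends $u_c$ to $a_vu_c$ if $\chi_l(c)=-1$.

Using the canonical conditional expectations, form
$$M_0=P,\qquad M_l=M_{l-1}*_{B_l}N_l,\qquad M=M_4.$$

For each remaining $w\in W$, choose a word for $w$ in $K$ and the $V_l$, and let $u_w$ be the corresponding product of canonical unitaries. These unitaries normalize $\mathcal A$ and satisfy the defining relations of $W$ modulo $\mathcal A$. Thus
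$$u_wfu_w^*=f\circ w^{-1}\ \ (f\in D),\qquad u_wu_{w'}\in\mathcal A\,u_{ww'},\qquad E_D(u_w)=0\ \ (w\ne1).\tag{3.5}$$
The last identity follows by induction on $l$: a reduced word in $W_l$ gives, up to a factor in $\mathcal A$, a reduced word in $M_l$.

So $M$ is a twisted crossed product of $D$ by $W$. Since $W$ preserves the measure, $\operatorname{Tr}=\int_E\circ\,E_D$ is a faithful normal semifinite trace on $M$. Let $p_i\in D$ be the indicator function of sheet $i$.

**Lemma 3.4.** *For each $i$, there is a countable group $\Gamma$ with $p_iMp_i\cong L(\Gamma)$.*

*Proof.* Let
$$\Gamma=\{p_i\,a\,u_w:\ a\in\mathcal A,\ w\in W\text{ preserves sheet }i\}.$$
By (3.5), this is a group of unitaries of $p_iMp_i$. It is countable because $p_i\mathcal A=\widehat X$. It generates $p_iMp_i$, because $\widehat X$ generates $L^\infty(X)$ and $p_iu_wp_i=0$ unless $w$ preserves sheet $i$. The trace of $p_iau_w$ is zero unless $w=1$ and $p_ia=p_i$. Hence the GNS representation of the trace is the regular representation of $\Gamma$. ∎

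**Proposition 3.5.** *For every $\Delta\in\operatorname{Centr}(\Lambda)$, some automorphism of $M$ scales $\operatorname{Tr}$ by $\operatorname{mod}(\Delta)$.*

*Proof.* In the coordinates (3.3), put $\Phi(y,\iota)=(\Delta y,\iota)$. This map scales the measure by $\operatorname{mod}(\Delta)$, preserves $Z_3$ and $Z_4$, and permutes the fibres of $s$ and those of $r$. Let $\theta_0\in\operatorname{Aut}(P)$ be the identity on $Q$ and $f\mapsto f\circ\Phi^{-1}$ on $D$.

It suffices to extend each $\theta_0|_{B_l}$ to an automorphism of $N_l$ commuting with the expectation onto $B_l$. The amalgamated free product of these automorphisms then commutes with $E_D$, so it scales the trace as required.

For $l=1,2$, we have $N_l=L(C_l)\bar\otimes(D\rtimes V_l)$. The action of $V_l$ on $E$ is free, so $D\rtimes V_l$ is the algebra of its orbit relation. Since $\Phi$ is an automorphism of this relation, the extension exists.

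Let $l=3,4$. Fix a basis $(v_m)_{m\ge1}$ of $V_l$. Let $\kappa$ be the character equal to $-1$ on $v_1$ and to $1$ on the other basis elements. For $e\notin Z_l$, let $m$ be least with $a_{v_m}(e)=-1$. Form a new basis by putting $v_m$ first and adding $v_m$ to every other $v_k$ with $a_{v_k}(e)=-1$. This defines a measurable family $\beta_e\in\operatorname{Aut}(V_l)$ with $a_{\beta_e(v)}(e)=\kappa(v)$. Put $\beta_e=\mathrm{id}$ for $e\in Z_l$.

The unitaries
$$u'_v=\sum_{v'\in V_l}1_{\{e:\ \beta_e(v)=v'\}}\,u_{v'}$$
present $N_l$ as another crossed product $B_l\rtimes V_l$, with the same expectation onto $B_l$. In the new action, $a_v$ is replaced by the function equal to $1$ on $Z_l$ and to $\kappa(v)$ off $Z_l$. This action commutes with $\theta_0$, so $\theta_0|_{B_l}$ extends by fixing every $u'_v$. ∎

## 4. Rigidity and the proof of Theorem C

Write $\mathcal M,\mathcal P,\mathcal Q,\mathcal D$ for the tensor products of $M,P,Q,D$ with $B(\ell^2)$. Let $(e_{mn})$ be the matrix units of $B(\ell^2)$. For a subgroup $G<W$, let $M_G$ be generated by $D$ and the $u_g$, $g\in G$, and put $\mathcal M_G=M_G\bar\otimes B(\ell^2)$. Thus $\mathcal M_K=\mathcal P$.

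Every $x\in L^2(\mathcal M)$ has a Fourier expansion $x=\sum_wx_wu_w$ with $x_w\in L^2(\mathcal D)$. For $T\subset W$ put
$$\|x\|_T^2=\sum_{w\in T}\|x_w\|_2^2.$$

An *embedding* will mean a nonzero normal $*$-homomorphism $\psi:Q\to\mathcal M$ with $\operatorname{Tr}(\psi(1))<\infty$. An *intertwiner* from $\psi$ to $\psi'$ is an element $x\in\psi'(1)\mathcal M\psi(1)$ with $\psi'(a)x=x\psi(a)$ for all $a\in Q$. We write $\psi\prec G$ if some nonzero partial isometry intertwines $\psi$ to an embedding with values in $\mathcal M_G$.

We use two known theorems.

**Popa's criterion** ([P2, Theorem 2.1]; semifinite form in [HR, Lemma 2.2]). If $\psi\not\prec G$, there are unitaries $a_n\in Q$ with $\|E_{\mathcal M_G}(x\psi(a_n)y)\|_2\to0$ for all $x,y\in\mathcal M$. In particular,
$$\|\psi(a_n)\|_{gGh}\to0\qquad\text{for all }g,h\in W.\tag{4.1}$$
The matrix amplification in the usual statement is absorbed by $B(\ell^2)\subset\mathcal M_G$.

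**The Ioana–Peterson–Popa theorem** ([IPP, Theorems 4.3 and 5.1]; see also [H, Theorem 5.6]). A property (T) II₁ subfactor of a corner of a tracial amalgamated free product $A_1*_{A_0}A_2$ intertwines, in Popa's sense, into $A_1$ or into $A_2$.

### 4.1 Locating copies of $Q$

**Lemma 4.1.**

(a) *If $G<W$ has the Haagerup property, then no embedding takes values in $\mathcal M_G$.*

(b) *Every intertwiner between two embeddings with values in $\mathcal P$ belongs to $\mathcal P$.*

(c) *$Q'\cap M=D$, and $M$ is a II$_\infty$ factor.*

(d) *Every embedding $\psi$ satisfies $\psi\prec K$.*

*Proof.* (a) Suppose $\psi$ takes values in $\mathcal M_G$, and put $q=\psi(1)$. Take normalized positive definite functions $\phi_n\in c_0(G)$ that tend pointwise to $1$. The associated Fourier multipliers, compressed to $q\mathcal M_Gq$, are subunital, subtracial, completely positive maps converging pointwise to the identity.

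By property (T), the convergence is uniform in $\|\cdot\|_2$ on $\psi(\mathcal U(Q))$. So for some $n$ and all $a\in\mathcal U(Q)$,
$$\sum_w|\phi_n(w)|\,\|\psi(a)_w\|_2^2\ge\tfrac12\operatorname{Tr}(q).$$
The finite set $T=\{w:|\phi_n(w)|\ge1/4\}$ therefore satisfies $\|\psi(a)\|_T^2\ge\operatorname{Tr}(q)/4$ for all such $a$. By Popa's criterion, $\psi\prec\{1\}$. This embeds $Q$ in a finite corner of the type I algebra $\mathcal D$, which is impossible.

(b) Let $x$ intertwine $\psi$ to $\psi'$, both with values in $\mathcal P$. Then $x\in L^2(\mathcal M)$. Fix $w\notin K$, and let $\xi$ be the part of the Fourier expansion of $x$ supported on $KwK$. Taking this part is a $\mathcal P$-bimodular operation, so $\psi'(a)\xi=\xi\psi(a)$ and $\psi'(1)\xi=\xi$. We must show that $\xi=0$.

Let $l$ be the type of the first edge of $[o,wo]$. By (a), $\psi'\not\prec C_l$. Choose unitaries $a_n$ satisfying (4.1) for $\psi'$ and $C_l$.

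Let $w_1,w_2\in KwK$. Each element of $T=K\cap w_2Kw_1^{-1}$ maps the first edge of $[o,w_1o]$ to the first edge of $[o,w_2o]$. Both edges have type $l$, so $T$ is contained in a set $gC_lh$. For $f_1,f_2\in\mathcal D\cap L^2(\mathcal D)$, comparing Fourier supports gives
$$\big|\langle\psi'(a_n)f_1u_{w_1},\,f_2u_{w_2}\psi(a_n)\rangle\big|\le\|f_1\|\,\|f_2\|\,\|\psi(1)\|_2\,\|\psi'(a_n)\|_T\longrightarrow0.$$
The vector $\xi$ is a limit of sums of vectors $fu_{w'}$ with $w'\in KwK$. Hence
$$\|\xi\|_2^2=\langle\psi'(a_n)\xi,\,\xi\psi(a_n)\rangle\longrightarrow0.$$

(c) Let $x\in Q'\cap M$. Then $p_ixp_j\otimes e_{11}$ intertwines the embeddings $a\mapsto ap_j\otimes e_{11}$ and $a\mapsto ap_i\otimes e_{11}$. By (b), $x\in P$, and so $x\in Q'\cap P=D$. Since $W$ acts ergodically on $E$, the algebra $M$ is a factor. Its trace is infinite and the finite corner $p_iMp_i$ contains a copy of $Q$, so it has type II$_\infty$.

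(d) By (c), we may conjugate $\psi$ so that $q=\psi(1)\in\mathcal D$. Put $N=q\mathcal Mq$. Let
$$\rho:\mathcal M\to\mathcal M\bar\otimes L(W),\qquad\rho(fu_w)=fu_w\otimes w\quad(f\in\mathcal D),$$
be the dual coaction. Then $\rho\psi(Q)$ is a property (T) subfactor of the finite algebra $N\bar\otimes L(W)$.

Apply the Ioana–Peterson–Popa theorem successively to the decompositions $W_l=W_{l-1}*_{C_l}(C_l\times V_l)$ for $l=4,3,2,1$. At each stage, cut the new homomorphism by the support of the conditional expectation of $vv^*$, where $v$ is the intertwiner. This ensures that the product of successive intertwiners is nonzero. We find that $\rho\psi(Q)$ intertwines into $N\bar\otimes L(G)$, where $G$ is $K$ or one of the groups $C_l\times V_l$.

With the trace $\operatorname{Tr}|_N\otimes\tau$, we have for $x\in N$
$$\big\|E_{N\bar\otimes L(G)}\big((1\otimes g^{-1})\rho(x)(1\otimes h^{-1})\big)\big\|_2=\|x\|_{gGh}.$$
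A sequence satisfying (4.1) would therefore contradict the intertwining just obtained, by [P2, Theorem 2.1]. Hence $\psi\prec G$. The groups $C_l\times V_l$ have the Haagerup property, so (a) forces $G=K$. ∎

**Proposition 4.2.** *Every $\theta\in\operatorname{Aut}(\mathcal M)$ can be composed with an inner automorphism so that it fixes $\mathcal Q$ pointwise.*

*Proof.* **Step 1: there is an isometry $U\in\mathcal M$ with $U\theta(\mathcal P)U^*\subset\mathcal P$.**

Let $z\in D$ be a nonzero projection of finite trace. By Lemma 4.1(d), a nonzero partial isometry $v$ intertwines $a\mapsto\theta(az\otimes e_{11})$ to an embedding $\psi$ with values in $\mathcal P$. By Lemma 4.1(c), $v^*v=\theta(z'\otimes e_{11})$ for a nonzero projection $z'\le z$ in $D$.

For $f\in D$, the element $v\theta(f\otimes e_{11})v^*$ intertwines $\psi$ to itself. It lies in $\mathcal P$ by Lemma 4.1(b). Multiplying by $\psi(Q)$ gives
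$$v\,\theta(P\otimes e_{11})\,v^*\subset\mathcal P.$$

By maximality, there is a countable partition of unity $(z_\alpha)$ in $D$ with partial isometries $v_\alpha$ that satisfy this inclusion and $v_\alpha^*v_\alpha=\theta(z_\alpha\otimes e_{11})$. Choose isometries $t_{\alpha,n}\in1\otimes B(\ell^2)$ with pairwise orthogonal ranges. Then
$$U=\sum_{\alpha,n}t_{\alpha,n}\,v_\alpha\,\theta(z_\alpha\otimes e_{1n})$$
is an isometry. For $x\in P$,
$$U\theta(xz_\alpha\otimes e_{mn})U^*=t_{\alpha,m}\,v_\alpha\theta(x\otimes e_{11})v_\alpha^*\,t_{\alpha,n}^*\in\mathcal P.$$

**Step 2: we may assume $\theta(\mathcal P)=\mathcal P$.**

Any isometry $y\in\mathcal M$ with $y\mathcal Py^*\subset\mathcal P$ lies in $\mathcal P$. Indeed, for each nonzero finite trace projection $q\in\mathcal D$, the element $yq$ intertwines $a\mapsto aq$ to $a\mapsto yaqy^*$, and Lemma 4.1(b) applies.

Let $U'$ be the isometry given by Step 1 for $\theta^{-1}$. By the preceding observation, the isometries
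$$y=U'\theta^{-1}(U),\qquad y'=U\theta(U')$$
both lie in $\mathcal P$. For $x\in\mathcal P$,
$$\theta^{-1}(U^*xU)=y^*\big(U'\theta^{-1}(x)U'^*\big)y\in\mathcal P.$$
Hence $U\theta(\mathcal P)U^*=p\mathcal Pp$, where $p=UU^*\in\mathcal P$. Since $p\ge y'y'^*$, the projection $p$ is equivalent to $1$ in $\mathcal P$. Choose an isometry $t\in\mathcal P$ with $tt^*=p$. The unitary $t^*U$ conjugates $\theta(\mathcal P)$ onto $\mathcal P$.

**Step 3.** Now $\theta$ preserves $\mathcal P=\mathcal Q\bar\otimes D$ and its centre $D$. The automorphism $\theta|_{\mathcal P}\circ(\mathrm{id}\otimes\theta|_D)^{-1}$ fixes $D$, so it is a measurable field of automorphisms of $\mathcal Q$. All of these are inner, by Lemma 3.1. A measurable choice of implementing unitaries gives a unitary $u\in\mathcal P$ such that $\operatorname{Ad}u^*\circ\theta$ fixes $\mathcal Q$ pointwise. ∎

### 4.2 Recovering the graph

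**Proposition 4.3.** *If $\theta\in\operatorname{Aut}(M)$ fixes $Q$ pointwise, then it scales $\operatorname{Tr}$ by an element of $\operatorname{mod}(\operatorname{Centr}(\Lambda))$.*

*Proof.* By Lemma 4.1(c), $\theta(D)=D$. Write $\theta(f)=f\circ\Phi^{-1}$, where $\Phi$ is a nonsingular automorphism of $E$. The automorphism $\theta$ also preserves each space
$$\mathcal E_l=\{x\in M:\ u_cxu_c^*=\chi_l(c)x\text{ for all }c\in C_l\}.$$

Put $G_l=\langle K,V_l\rangle$. We first show that $\mathcal E_l\subset M_{G_l}$. For $x\in\mathcal E_l$, the function $w\mapsto\|(p_ixp_j)_w\|_2$ is square summable. By (3.5), it is invariant under conjugation by $C_l$. So each $w$ in its support commutes with a nontrivial element of $C_l$, and Lemma 3.2 gives $w\in G_l$.

*The source and range maps.* Let $l=1,2$. The space $\mathcal E_l$ contains $u_v$ for every $v\in V_l$, and $M_{G_l}$ commutes with the fixed point algebra $D^{V_l}$. Hence $D\cap\mathcal E_l'=D^{V_l}$. These two algebras consist of the functions of $s$ and the functions of $r$, respectively. Since $\theta$ preserves both, there are nonsingular automorphisms $\Delta_1,\Delta_2$ of $Y$ with
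$$s\circ\Phi=\Delta_1\circ s,\qquad r\circ\Phi=\Delta_2\circ r.$$

*The colours.* Let $l=3,4$. Then $D$ is central in $M_{G_l}$. By (3.4), the twisting vanishes over $Z_l$, so
$$1_{Z_l}M_{G_l}=L^\infty(Z_l)\bar\otimes L(G_l).$$
By the choice (3.1) of $\chi_l$, it follows that $1_{Z_l}\mathcal E_l=0$. On the other hand, $1_{\{a_v=-1\}}u_v\in\mathcal E_l$ for each $v\in V_l$, and the sets $\{a_v=-1\}$ cover $E\setminus Z_l$. Thus $1-1_{Z_l}$ is the supremum of the left supports of the elements of $\mathcal E_l$. So $\Phi$ preserves $Z_3$ and $Z_4$, and hence the set of marked edges.

*Conclusion.* For almost every $y$, the map $\Phi$ is a bijection from $s^{-1}(y)$ onto $s^{-1}(\Delta_1y)$. It sends the edges from $y$ to $\lambda y$ onto the edges from $\Delta_1y$ to $\Delta_2(\lambda y)$. By (∗), $\Delta_2(\lambda y)=\lambda'\Delta_1y$ for some $\lambda'\in\Lambda$. Counting marked edges gives $n(\lambda')=n(\lambda)$, so $\lambda'=\lambda$.

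Taking $\lambda$ to be the identity shows that $\Delta_1=\Delta_2$. Therefore $\Delta_1\in\operatorname{Centr}(\Lambda)$. Since $\Phi$ is a fibrewise bijection over $\Delta_1$, it scales the measure of $E$ by $\operatorname{mod}(\Delta_1)$. So $\theta$ scales $\operatorname{Tr}$ by $\operatorname{mod}(\Delta_1)$. ∎

*Proof of Theorem C.* By Lemmas 3.4 and 4.1(c), $p_iMp_i\cong L(\Gamma)$ is a II₁ factor. Thus $\Gamma$ is icc, and $\mathcal F(L(\Gamma))$ is the group of trace scaling constants of $\operatorname{Aut}(\mathcal M)$. By Proposition 3.5, it contains $\operatorname{mod}(\operatorname{Centr}(\Lambda))$.

Conversely, by Proposition 4.2, every automorphism of $\mathcal M$ fixes $Q\bar\otimes B(\ell^2)$ pointwise after composition with an inner automorphism. It then has the form $\theta\otimes\mathrm{id}$, where $\theta\in\operatorname{Aut}(M)$ fixes $Q$ pointwise. By Proposition 4.3, its scaling constant lies in $\operatorname{mod}(\operatorname{Centr}(\Lambda))$. ∎
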